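# Long wave limit of incompressible viscous surface waves beyond the formation of hydraulic jumps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a two-dimensional layer of viscous incompressible fluid over a flat frictionless bottom, with gravity and surface tension acting on its free surface. It is proved that every sufficiently small bounded disturbance, of arbitrary horizontal extent and energy, generates a global strong solution which stays small. This allows one to justify the long wave limit for all time, at fixed amplitude and for a fixed fluid. Along subsequences the solutions converge strongly to entropy solutions of the inviscid Saint-Venant system, and the viscous dissipation converges to the energy lost by the limit. In particular, periodic waves of length $L$ lose their energy in a time of order $L$, rather than the viscous time $L^2$. The main difficulty is that the limit develops shocks and has no bounded invariant region away from vacuum. The key observations are that a Fisher information estimate produces backward characteristics which avoid the shock layers, and that the Riemann invariants cannot drift along the characteristics issuing from a point of least depth.

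## 1. Introduction

### 1.1. Formulation

The fluid occupies $\Omega(t)=\{(x,y):x\in\mathbb R,\ 0<y<h(t,x)\}$. The density, gravity and rest depth are normalized to one, and $\eta=h-1$. The velocity $u$ and the pressure $p$, from which the rest pressure has been subtracted, solve

$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p-\nu\Delta u=0,\quad \nabla\cdot u=0&\text{in }\Omega(t),\\
p\,n-2\nu(\mathbb Du)n=(\eta-\sigma H)n,\quad h_t=u_2-h_xu_1&\text{on }\{y=h\},\\
u_2=0,\quad \partial_yu_1=0&\text{on }\{y=0\}.
\end{cases}\tag{1.1}
$$

Here $\mathbb Du=\frac12(\nabla u+\nabla u^t)$, $n$ is the outer unit normal, and $H=\partial_x(h_x/\sqrt{1+h_x^2})$. The constants $\nu,\sigma>0$ are arbitrary and fixed. This is the system of Wang and Xin [WX] for planar flows with zero bottom friction.

The depth and the discharge $m=\int_0^hu_1\,dy$ satisfy $h_t+m_x=0$. The energy balance is

$$
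\mathfrak e_t+\mathfrak q_x=-2\nu\int_0^h|\mathbb Du|^2dy,\tag{1.2}
$$

where

$$
\mathfrak e=\int_0^h\frac{|u|^2}2dy+\frac{\eta^2}2+\sigma\big(\sqrt{1+\eta_x^2}-1\big),\qquad
\mathfrak q=\int_0^h\Big(u_1\big(\tfrac12|u|^2+p\big)-2\nu(\mathbb Du\,u)_1\Big)dy-\frac{\sigma\eta_t\eta_x}{\sqrt{1+\eta_x^2}} .
$$

We fix the domain by setting $(v,q)(t,x,\xi)=(u,p)(t,x,\xi h)$ for $0<\xi<1$. We write $W=(v,q,\eta)$ and $\bar u=m/h=\int_0^1v_1\,d\xi$.

Waves of length $1/\delta$ are observed in the variables $(\delta t,\delta x,\delta y)$. In these variables the viscosity is $\delta\nu$, the surface tension is $\delta\sigma$, the depth is $\delta$ and the gravity is $1/\delta$. The formal limit as $\delta\to0$ is the Saint-Venant system

$$
h_t+m_x=0,\qquad m_t+\Big(\frac{m^2}h+\frac{h^2}2\Big)_x=0.\tag{1.3}
$$

We denote its flux by $F$. Its solutions develop shocks, called hydraulic jumps or bores. A bounded weak solution is an *entropy solution* if

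$$
E_t+Q_x\le0,\qquad E=\frac{m^2}{2h}+\frac{(h-1)^2}2,\qquad Q=m\Big(\frac{m^2}{2h^2}+h-1\Big).\tag{1.4}
$$

Since Rayleigh [R], the energy lost at a jump has been attributed to dissipation in the fluid, although its amount does not depend on the viscosity. Our purpose is to derive (1.3), (1.4) and this identification from (1.1).

### 1.2. Previous works

Small global viscous surface waves over a no-slip bottom were constructed by Beale [B] with surface tension, and by Guo and Tice [GT] without it. These results require small total energy. A wave of fixed amplitude and length $1/\delta$ has energy of order $1/\delta$, so results of this type do not apply to it.

For the vanishing viscosity limit, Masmoudi and Rousset [MR] obtained uniform conormal estimates. Wang and Xin [WX] made such estimates uniform in the surface tension as well. In both works the time interval is short, the limit is Lipschitz, and no energy is lost.

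System (1.3) was derived from the inviscid water wave equations by Kano and Nishida [KN], Alvarez-Samaniego and Lannes [AL], and Iguchi [I], as long as the limit is smooth. Starting from the Navier–Stokes equations, Gerbeau and Perthame [GP] derived a viscous Saint-Venant system formally, and Bresch and Noble [BN] justified such a system. Yu [Y] recently justified the thin-film equation globally in time. Stevenson and Tice [ST] constructed traveling bores down an incline from viscous Saint-Venant profiles. In these viscous results, viscosity remains present in the limiting model.

For one-dimensional systems, Glimm and Lax [GL] constructed entropy solutions from small $L^\infty$ data. Viscous limits with shocks were obtained by DiPerna [DP] and Bianchini and Bressan [BB] for artificial viscosity, and by Chen and Perepelitsa [CP] and Chen, Kang and Vasseur [CKV] for the compressible Navier–Stokes equations. We know of no earlier derivation of discontinuous solutions of (1.3) from (1.1) for a fixed fluid.

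## 2. Main results

### 2.1. Statement of the results

A *cell* is a set $\square=(n-2,n)\times(i-1,i+1)$ in the $(t,x)$ plane, with integers $n\ge2$ and $i$. Let $[W]_{k,\square}$ be the sum over $j\le k$ of the norms of $\partial_x^jW$, above $\square$, in the class

$$
v\in H^1_tL^2\cap L^2_tH^2,\qquad q\in L^2_tH^1,\qquad \eta\in L^2_tH^{5/2}\cap H^1_tH^{3/2}.\tag{2.1}
$$

The initial velocity is always assumed divergence free and tangent to the bottom. The size of the data is measured by

$$
\sup_{i\in\mathbb Z}\Big(\|v_0\|_{H^{12}((i-1,i+1)\times(0,1))}+\|\eta_0\|_{H^{13}(i-1,i+1)}\Big)\le a.\tag{2.2}
$$

No decay, periodicity or bound on the total variation is imposed.

**Theorem 2.1.** *Let $\nu,\sigma>0$. There exist $a_0,C>0$ such that, if (2.2) holds with $a\le a_0$, then (1.1) has a global strong solution with*

$$
\sup_\square\,[W]_{11,\square}\le a^{1/10}.\tag{2.3}
$$

*It is the only solution satisfying (2.3). Moreover, the sum of $[\partial_xW]^2_{10,\square}$ over the cells in any square of side $L$ is at most $CL$.*

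Now take a family of such solutions indexed by $\delta\to0$. For each quantity $f$ of the solution with index $\delta$, write $f^\delta(t,x)=f(t/\delta,x/\delta)$. The rescaled dissipation is

$$
\mathcal D^\delta=\frac{2\nu}\delta\Big(\int_0^h|\mathbb Du|^2dy\Big)^\delta .
$$

**Theorem 2.2.** *Assume that the data satisfy (2.2) with $a=a_0$, and that $(h^\delta,m^\delta)(0)\rightharpoonup(h_0,m_0)$ weakly-$*$ in $L^\infty(\mathbb R)$. Then, along a subsequence,*

$$
(h^\delta,m^\delta)\to(h,m),\qquad v^\delta\to(m/h,0)
$$

*in $L^p$ on every bounded subset of $\{t\ge0\}$, for all $p<\infty$. The limit is a global entropy solution of (1.3) with data $(h_0,m_0)$ and $h\ge\frac12$. Furthermore,*

$$
\mathcal D^\delta\rightharpoonup-\big(E(h,m)_t+Q(h,m)_x\big)\quad\text{as measures on }\{t>0\}.\tag{2.4}
$$

*If also $\mathfrak e^\delta(0)\rightharpoonup E(h_0,m_0)$, then (1.4) holds up to $t=0$ with initial energy $E(h_0,m_0)$.*

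The next theorem shows that the measure in (2.4) does not vanish in general.

**Theorem 2.3.** *There is a function $\Upsilon$, depending only on $\nu$ and $\sigma$, with $\Upsilon(0+)=0$ and the following property. Let the data satisfy (2.2) with $a=a_0$ and have period $L\ge1$. Let $h_*,m_*$ be the means of $h,m$. Then*

$$
0\le\frac1L\int_0^L\mathfrak e(t,x)\,dx-E(h_*,m_*)\le\Upsilon(L/t).
$$

**Remark 2.4.** Every measurable $(h_0,m_0)$ sufficiently close to $(1,0)$ in $L^\infty$ occurs in Theorem 2.2, with convergence of the initial energy. One mollifies $h_0(\delta x)$ and $(m_0/h_0)(\delta x)$ at scale $\delta^{-1/2}$ and takes $u_0=(\bar u,-y\bar u_x)$. Small dam-break data are an example.

**Remark 2.5.** The threshold $a_0$ is independent of $\delta$ but depends on $\nu$ and $\sigma$. We do not treat large jumps, bottom friction or three-dimensional motions. We also do not prove uniqueness of the limit after shocks have formed.

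### 2.2. Strategy of the proof

Almost all of the work goes into (2.3). We first correct the discharge in the manner of Bresch and Desjardins [BD] and obtain

$$
U_t+F(U)_x=2\nu U_{xx}+R_x ,
$$

where $R$ is of higher order but depends on the whole fluid motion. Let $w,z$ be the Riemann invariants, both normalized to increase with the depth.

There are two difficulties. First, $R$ destroys the maximum principle, and its effect at a shock is not integrable in time. Second, a shock of one family lowers the other invariant. This sign gives the convex invariant regions of Chueh, Conley and Smoller [CCS], which bound $w$ and $z$ from above. It gives no lower bound. Energy estimates allow a small loss at every dyadic scale, and the number of scales is unbounded.

To overcome the first difficulty we use the nonlinear adjoint method of Evans [E]. The remainder $R$ is controlled by the dissipation of the Fisher information of the adjoint density. In a suitable mixture of Eulerian and Lagrangian coordinates, that dissipation is controlled in turn by the favorable terms. The streamlines of the density are then backward characteristics along which the squared gradient is integrable, uniformly in time.

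Such a curve carries a mean value $k(s)$ of its invariant at each time scale $s$. Entropy inequalities show that $k$ is almost increasing in $s$. They also bound its increments by the nearby dissipation. This step is modeled on Dafermos's generalized characteristics [Da].

To overcome the second difficulty we minimize a penalized depth over all points and scales. Between the two characteristics issuing from a minimizer, the solution is then almost constant. Its oscillation $\tau$ is at most a power, close to one, of the increment $\Delta$ of $k$. A one-sided estimate for the incoming waves and a relative energy estimate along a curve, a device used in [LV], then give $\Delta\lesssim\tau^{1+\alpha}\log(1/\tau)$ for some $\alpha>0$. This is a contradiction.

We write $f\lesssim g$ for $f\le Cg$, where $C$ depends only on $\nu,\sigma$. The letter $c$ denotes a small constant of the same kind. The exponents

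$$
\beta=\tfrac1{2000},\qquad b=\tfrac\beta{10},\qquad\alpha=\tfrac b{1000},\qquad\iota=\tfrac\alpha{100}
$$

are fixed throughout. The amplitude $A$ is chosen small after all other constants, and $o(1)$ refers to $A\to0$.

Section 3 derives the averaged equations, Section 4 constructs the characteristics, and Section 5 contains the entropy estimates. The $L^\infty$ bound is proved in Section 6 and the theorems in Sections 7 and 8. The linear theory is in Appendix A.

## 3. Equations satisfied by the averaged unknowns

In Sections 3–6, $W$ is a solution on $[0,T]$, where $T\ge2$ is an integer, and

$$
\sup_\square\,[W]_{11,\square}\le A,\qquad a\le A^{10}.\tag{3.1}
$$

No constant depends on $T$.

### 3.1. Slow variation

Set

$$
\Psi=\partial_xW,\qquad G=[\Psi]_{10,\square},\qquad G'=[\partial_x\Psi]_{9,\square},\qquad\Gamma=A^2+\sup G .
$$

We regard $G$ and $G'$ as functions of $(t,x)$ by taking the maximum over the closed cells containing the point. A *$\kappa$-weight* is a smooth function $\varpi(t,x)>0$, exponentially decaying in $x$, whose derivatives of positive order are $O(\kappa\varpi)$. We write $\|f\|_\varpi^2=\iint\varpi|f|^2$ and $a_\varpi^2=a^2\int\varpi(0,x)\,dx$. Let $\kappa_0$ be as in Lemma A.1.

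**Lemma 3.1.** *If $\varpi$ is a $\kappa$-weight and $A^{1/2}\le\kappa\le\kappa_0$, then*

$$
\|G\|_\varpi\lesssim\|(\eta_x,\bar u_x)\|_\varpi+a_\varpi,\qquad\|G'\|_\varpi\lesssim\kappa^{1/4}\|G\|_\varpi+\kappa^{-1}a_\varpi.\tag{3.2}
$$

*Moreover, $\sup G'\lesssim A^{1/24}\Gamma$.*

*Proof.* By (A.2), $\Psi$ solves the linear problem with a right side of size $O(AG)$ and initial data of size $O(a)$. Thus (3.2) follows from Lemma A.1.

Next take $\kappa=A^{1/3}$ and

$$
\varpi=\operatorname{sech}(\kappa(t-t_0))\operatorname{sech}(\kappa(x-x_0)).\tag{3.3}
$$

Applying (A.4) to $\Psi,\partial_x\Psi,\dots,\partial_x^7\Psi$ gives

$$
\sup_\square\,[\partial_x^8\Psi]_{2,\square}\lesssim\kappa^2\kappa^{-1}\Gamma+\kappa^{-2}(A\Gamma+a)\lesssim A^{1/3}\Gamma .
$$

Interpolation between $\Psi$ and $\partial_x^8\Psi$ proves the last assertion. $\blacksquare$

**Lemma 3.2.** *For a suitable $c>0$, put $\hat G(t,x)=ae^{-ct}+\sup_\square e^{-c\,\mathrm{dist}((t,x),\square)}G(\square)$. Then $|v_1-\bar u|+|v_2|\lesssim\hat G$.*

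*Proof.* Incompressibility gives

$$
v_2=-\partial_x\Big(h\int_0^\xi v_1\Big)+\xi h_xv_1,\tag{3.4}
$$

so $|v_2|\lesssim G$. For fixed $x$, the horizontal momentum equation has the form $\partial_tv_1-\nu h^{-2}\partial_\xi^2v_1=f$. Every term of $f$ contains an $x$-derivative, or $v_2$, or $h_t=-m_x$. Hence the $L^2_tL^2_\xi$ norm of $f$ on a unit time interval is $O(G)$.

We have $\partial_\xi v_1=0$ at $\xi=0$. At the surface, the tangential stress condition reads $(1-h_x^2)(\partial_yu_1+\partial_xu_2)=4h_x\partial_xu_1$. Together with incompressibility it gives $|\partial_\xi v_1|\lesssim|\partial_xv|\lesssim G$ at $\xi=1$. After a change of time, Duhamel's formula for the Neumann heat kernel on $(0,1)$ bounds $v_1-\bar u$ as claimed. $\blacksquare$

### 3.2. The reduced system

Define

$$
M=\int_0^hyu_2\,dy,\qquad\tilde m=m+\partial_x(2\nu h+M),\qquad U=(h,\tilde m),\qquad\bar U=(1,0).
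$$

Given a positive function $\mathcal G$, we write $f\preceq g$ if

$$
f\le g+\partial_tJ_0+\partial_xJ_1\quad\text{on }(0,T)\times\mathbb R,\qquad|J_0|+|J_1|\le C_\varepsilon\mathcal G^2,
$$

where $J_0,J_1,\partial_tJ_0,\partial_xJ_1$ are bounded and continuous. Here $\varepsilon$ is the parameter of the next proposition.

**Proposition 3.3.** *The function $U$ solves*

$$
U_t+F(U)_x=2\nu U_{xx}+R_x,\qquad R=S_x+N.\tag{3.5}
$$

*Put $\mathcal R=|R|+|R_x|+|U_{xx}|$. For each $\varepsilon>0$ and all sufficiently small $A$, there is a continuous function $\mathcal G>0$, comparable at points a unit distance apart, such that*

$$
|U-\bar U|\lesssim A,\qquad\mathcal G\lesssim A^2,\qquad\mathcal R\lesssim A^{2+1/48},\tag{3.6}
$$

$$
\hat G+|U_t|+|U_x|+|S|+\mathcal R\le C_\varepsilon\mathcal G,\qquad|N|\le C_\varepsilon\mathcal G^2,\tag{3.7}
$$

$$
\mathcal G^2+|S|^2+\varepsilon^{-1}\mathcal R^2\preceq C_0|U_x|^2,\tag{3.8}
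$$

*with $C_0$ independent of $\varepsilon$. In addition, for every $x_0$,*

$$
|U(t,x_0)-\bar U|^2+\int_{|x-x_0|\le t+1}|U(t,x)-\bar U|^2dx\lesssim a^2(t+1).\tag{3.9}
$$

*Proof.* *Step 1: the equations.* Integrate the horizontal momentum equation over the depth. Do the same with $y$ times the vertical one. The boundary conditions give

$$
m_t+\partial_x\Big[\int_0^h(u_1^2+p-2\nu\partial_xu_1)\,dy-\frac{\eta^2}2-\frac\sigma{\sqrt{1+h_x^2}}\Big]=0,
$$

$$
\int_0^h(u_2^2+p-2\nu\partial_yu_2)\,dy=h(\eta-\sigma H)+M_t+\partial_x\int_0^hy\big(u_1u_2-2\nu(\mathbb Du)_{12}\big)dy .
$$

Eliminating the pressure, we find

$$
m_t+\partial_x\Big[\frac{m^2}h+\frac{h^2}2-4\nu h\bar u_x+M_t+\partial_xS_0+N_0\Big]=0,
$$

where

$$
S_0=\int_0^hy\big(u_1u_2-2\nu(\mathbb Du)_{12}\big)dy-\frac{\sigma hh_x}{\sqrt{1+h_x^2}},
$$

$$
N_0=\int_0^h\big((u_1-\bar u)^2-u_2^2\big)dy+4\nu h_x(u_1|_{y=h}-\bar u)+\sigma\Big(1-\frac{1-h_x^2}{\sqrt{1+h_x^2}}\Big).
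$$

With $m'=\tilde m-m$, substitution yields (3.5) with

$$
S=(M,\ 2\bar uM-S_0-2\nu m'),\qquad N=(0,\ m'^2/h-2\bar u_xM-N_0).
$$

By Lemma 3.2 and (3.4), $|\partial_x^jS|\lesssim\hat G$ and $|\partial_x^jN|\lesssim\hat G^2$ for $j\le5$. Each term of $S_{xx}$ or $U_{xx}$ either contains two $x$-derivatives on one factor, or has two factors of size $\hat G$. Therefore

$$
|S_{xx}|+|U_{xx}|\lesssim G'+A\hat G,\qquad|(\eta_x,\bar u_x)|\lesssim|U_x|+G'+A\hat G.\tag{3.10}
$$

*Step 2: $\Gamma\lesssim A^2$.* Lemma 3.1 with $\kappa=\kappa_0$, together with (3.10), gives $\Gamma\lesssim A^2+\sup|U_x|$.

Let $\mathsf K(t)$ be the kernel of $\partial_t+F'(\bar U)\partial_x-2\nu\partial_x^2$. It satisfies $\|\partial_x^j\mathsf K(t)\|_{L^1}\lesssim t^{-j/2}$. Apply Duhamel's formula on an interval of length $t_1$, or from the initial time if that is nearer. We obtain

$$
|U_x|\lesssim a+At_1^{-1/2}+A\Gamma t_1^{1/2}+\Gamma\int_0^{t_1}\min(A^{1/24}t^{-1/2},t^{-3/2})\,dt+\Gamma^2\log(2+t_1).
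$$

The integral is $O(A^{1/48})$. Taking $t_1=cA^{-2}$ gives $\Gamma\lesssim A^2$. The bound for $\mathcal R$ in (3.6) follows from (3.10) and interpolation between $S$ and $S_{xx}$.

*Step 3: the function $\mathcal G$.* Let $K=\frac14\kappa^2e^{-\kappa|t|-\kappa|x|}$ with $\kappa$ small. Extend functions by zero outside $0\le t\le T$, and set $\mathcal G^2=K*\hat G^2$. Then (3.6) and (3.7) hold.

Use (3.2) and (3.10) with the weight (3.3), together with $\|S_x\|_\varpi^2\lesssim\|S\|_\varpi\|S_{xx}\|_\varpi+\kappa\|S\|_\varpi^2$. This gives

$$
K*\big(\hat G^2+|S|^2+\kappa^{-1/4}\mathcal R^2\big)\le C_0\,K*|U_x|^2+C_\kappa a^2e^{-\kappa t}.
$$

We take $\kappa\le\varepsilon^4$. The last term is $\preceq0$, because $a^2e^{-\kappa t}\le C_\kappa\mathcal G^2$.

In one variable, the Dirac mass minus $\frac\kappa2e^{-\kappa|t|}$ is the derivative of $\frac12\operatorname{sgn}(t)e^{-\kappa|t|}$. Apply this in $t$ and then in $x$. It follows that $f\preceq K*f\preceq f$ for every continuous $f=O(\hat G^2)$. This proves (3.8).

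*Step 4: the energy.* Let $L$ be large, $\varpi=\operatorname{sech}((x-x_0)/L)$, and $\mathfrak E_n=a^2L+\sup_{t\le n}\int\varpi\,\mathfrak e\,dx$. Apply (A.3) to $W$ on $[0,n]$ with the weight $\varpi e^{-\kappa_0(n-t)}$. The sum of $\varpi[W]^2_{11,\square}$ over the cells ending at time $n$ is then $O(\mathfrak E_n)$.

Since $\iint_\square|\mathfrak q|\lesssim[W]^2_{11,\square}$, (1.2) gives $\mathfrak E_n\lesssim a^2L+L^{-1}\sum_{j\le n}\mathfrak E_j$. Hence $\mathfrak E_n\lesssim a^2L$ for $n\le L$, which implies (3.9). $\blacksquare$

The number $\varepsilon$ will be fixed, in terms of $\nu$ and $\sigma$ only, so that Lemma 4.1 and (5.3) below hold. Except in their proofs, we suppress the dependence on $\varepsilon$.

## 4. Backward characteristics

The Riemann invariants of $U$ and their speeds are

$$
w=\frac{\tilde m}h+2\sqrt h-2,\quad z=-\frac{\tilde m}h+2\sqrt h-2,\qquad\lambda=1+\frac{3w-z}4,\quad\lambda'=-1-\frac{3z-w}4 .
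$$

The reflection $x\mapsto-x$ exchanges $w$ and $z$. So each statement of Sections 4 and 5 has a mirror image, which we use freely. Computing the Hessian of $w$ with respect to $U$, we get from (3.5)

$$
w_t+\lambda w_x-2\nu w_{xx}=-\frac\nu{4\sqrt h}\big(3z_x^2-2w_xz_x-5w_x^2\big)+\nabla_Uw\cdot R_x.\tag{4.1}
$$

### 4.1. The adjoint density

Fix $X=(t_0,x_0)$. Let $\rho$ be the probability density solving

$$
\rho_t+(\lambda\rho)_x+2\nu\rho_{xx}=0\quad(t<t_0),\qquad\rho(t_0,x)=\text{const}\cdot\operatorname{sech}\big(A^{15/16}(x-x_0)\big).
$$

The quotient $\rho/\rho(t_0)$ solves a uniformly parabolic equation whose coefficients have bounded $x$-derivatives. Thus the $x$-derivatives of $\log\rho$ used below are bounded, which justifies the integrations by parts.

Put $\vartheta=3+h$ and introduce the coordinate $Y$ by $dY=\vartheta\,dx-m\,dt$. Set $\tilde\rho=\rho/\vartheta$ and $\pi=\partial_Y\log\tilde\rho$. For $0\le r\le t_0$ write

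$$
\langle f\rangle=\int_{t_0-r}^{t_0}\!\int\rho f\,dx\,dt,\qquad\mathcal I=\langle\pi_Y^2+\pi^4\rangle,\qquad s_0=A^{-9/4}.
$$

**Lemma 4.1.** *One has $\langle\mathcal G^2\rangle+\mathcal I\lesssim A$. If $r\ge s_0$, then*

$$
\langle w_x^2+\mathcal R^2+A^2\mathcal G^2\rangle+\mathcal I\lesssim A^4r^{1-1/192}.\tag{4.2}
$$

*Proof.* In the variables $(t,Y)$ we have $\tilde\rho_t+(\mathsf v\tilde\rho)_Y=0$, where

$$
\mathsf v=\mathsf v_0+2\nu\vartheta^2\pi,\qquad\mathsf v_0=\vartheta\lambda-\tilde m+4\nu h_x+R_1 .
$$

The choice of $\vartheta$ makes $\vartheta\lambda-\tilde m=4+3w+O(|U-\bar U|^2)$, with no term linear in $z$. Hence $|\partial_Y\mathsf v_0|\lesssim|w_x|+A|U_x|+\mathcal R$. Integration by parts gives

$$
\frac d{dt}\int\tilde\rho\pi^2dY=2\int\tilde\rho\,\mathsf v_Y\pi_Y\,dY,\qquad
\int\tilde\rho\pi^4dY=-3\int\tilde\rho\pi^2\pi_Y\,dY\le9\int\tilde\rho\pi_Y^2\,dY .
$$

Since $\int\tilde\rho\pi^2dY\lesssim A^{15/8}$ at $t_0$, Young's inequality yields

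$$
\mathcal I\le C\big(A^{15/8}+\langle w_x^2+\mathcal R^2+A^2|U_x|^2\rangle\big),\tag{4.3}
$$

with $C$ independent of $\varepsilon$.

Put $\mathfrak o=A^{15/8}+A(\mathcal I+\langle\mathcal G^2\rangle)$. We have $\rho_x/\rho=\vartheta\pi+h_x/\vartheta$, and so $|\rho_t|+|\rho_x|\le C_\varepsilon\rho(|\pi|+\pi^2+|\pi_Y|+\mathcal G)$. Also $|\pi|\mathcal G^2\le\mathcal G^{1/2}(\pi^4+\mathcal G^2)$. Therefore $f\preceq g$ implies $\langle f\rangle\le\langle g\rangle+C_\varepsilon\mathfrak o$. In particular,

$$
\langle\mathcal G^2+|S|^2+\varepsilon^{-1}\mathcal R^2\rangle\le C_0\langle|U_x|^2\rangle+C_\varepsilon\mathfrak o.\tag{4.4}
$$

Let $\psi$ be a fixed quadratic polynomial with $|\psi'(w)|\le2$. By (4.1),

$$
\int\rho\,\psi(w)\,dx\,\Big|_{t_0-r}^{t_0}=-\Big\langle2\nu\psi''w_x^2+\frac{\nu\psi'}{4\sqrt h}(3z_x^2-2w_xz_x-5w_x^2)\Big\rangle+\mathcal E,\tag{4.5}
$$

where $\mathcal E=\langle\psi'\nabla_Uw\cdot(S_{xx}+N_x)\rangle$. Moving all derivatives off $S$ and $N$ gives

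$$
|\mathcal E|\le C\sup|\psi'(w)|\,\mathcal I^{1/2}\langle|S|^2\rangle^{1/2}+C(1+|\psi''|)\langle\mathcal R|S|\rangle+C_\varepsilon\mathfrak o.\tag{4.6}
$$

Take $\psi=w+Bw^2$. If $\varepsilon$ is small in terms of $B$, then (4.3), (4.4) and (4.6) give

$$
|\mathcal E|\le\tfrac\nu4\langle|U_x|^2\rangle+C\langle w_x^2\rangle+C_\varepsilon\mathfrak o,
$$

with $C$ independent of $B$. Since $|U_x|^2=(\frac12+O(A))(w_x^2+z_x^2)$, the first term on the right of (4.5) is at most

$$
-(\nu-o(1))\langle|U_x|^2\rangle-\nu(4B-2)\langle w_x^2\rangle .
$$

Choose $B$ large and then $\varepsilon$ small. By (4.3) and (4.4), $\mathfrak o\lesssim A^{15/8}+A\langle|U_x|^2\rangle$. The left side of (4.5) is $O(A)$. Hence $\langle|U_x|^2\rangle\lesssim A$, which proves the first assertion.

Now take $\psi=w^2$. Then (4.5) and (4.6) give

$$
\langle w_x^2\rangle\lesssim A^{15/8}+\langle\mathcal R\mathcal G\rangle\lesssim A^{15/8}+\min(A,A^{4+1/48}r).
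$$

For $r\ge s_0$ this is $O(A^4r^{1-1/192})$, as one sees by separating $r\le A^{-4}$ from $r\ge A^{-4}$. The same bound holds for $\langle\mathcal R^2+A^2\mathcal G^2\rangle$, and then for $\mathcal I$ by (4.3). $\blacksquare$

### 4.2. Good paths

For a Lipschitz curve $x=\gamma(t)$, $0\le t\le t_0$, put

$$
e=|w_x|+\mathcal R+A\mathcal G+A|\dot\gamma-\lambda|,
$$

evaluated on the curve. Quantities on $\gamma$ will be regarded as functions of the backward time $r=t_0-t$. We call $\gamma$ a *good path from $X$* if $|\gamma(t_0)-x_0|\le A^{-1}$ and

$$
\int_0^se\,dr\le A^2s^{1-\beta}\qquad(s_0\le s\le t_0).\tag{4.7}
$$

We call it *admissible* if the same holds with $\beta/2$ in place of $\beta$.

**Proposition 4.2.** *If $t_0\ge s_0$, there are good paths $\gamma^\pm$ from $X$ such that*

$$
\pm\Big(\frac1{s_0}\int_0^{s_0}w|_{\gamma^\pm}\,dr-w(X)\Big)\ge-CA^{1+2\beta}.
$$

*Proof.* Solve $\dot\gamma=\lambda+2\nu\rho_x/\rho$, with $\gamma(t_0)$ distributed according to $\rho(t_0)$. Then $\gamma(t)$ has law $\rho(t)$, and $|\dot\gamma-\lambda|\lesssim|\pi|+\mathcal G$.

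By (4.2) and Hölder's inequality, the expectation of $\int_0^se\,dr$ is $O(A^2s^{1-1/768})$. Apply Chebyshev's inequality at $s=\min(2^js_0,t_0)$ for all $j\ge0$. It shows that $\gamma$ is good with probability $1-O(A^{2\beta})$.

By (3.6), $\int\rho w\,dx=w(X)+O(A^{17/16})$ at time $t_0$. By (4.3), (4.5) and (4.6) with $\psi=w$, this integral changes by $O(A^{7/4})$ during the time $s_0$. So the mean of $w$ over $0\le r\le s_0$ has expectation $w(X)+O(A^{1+2\beta})$, conditionally on $\gamma$ being good. $\blacksquare$

## 5. Entropy estimates along characteristics

### 5.1. Two families of entropies

An entropy pair $(\Phi,\phi)$ of (1.3) satisfies $\phi_w=\lambda\Phi_w$ and $\phi_z=\lambda'\Phi_z$. Thus $\Phi$ solves a linear hyperbolic equation whose characteristics are the coordinate lines, and it can be prescribed on $\{w=k\}$ and $\{z=0\}$. Below, $|k|\lesssim A$.

Let $\Phi=\phi=0$ on $\{w=k\}$, and $\Phi(w,0)=\frac83(w-k)+B(w-k)^2$. The coefficient of $z_x^2$ in the Hessian of $w$ is positive, so $\Phi$ is uniformly convex in $U$ when $B$ is large.

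For a second pair $(\Theta,\theta)$, prescribe $\Theta(w,0)=\frac43$. On $\{w=k\}$ require $\theta=\lambda\Theta$, which amounts to the equation $\lambda_z\Theta+(\lambda-\lambda')\Theta_z=0$. Then subtract a large multiple of $(\Phi,\phi)$, so that $\Theta$ is uniformly concave.

Since $\partial_w(\lambda\Phi-\phi)=\frac34\Phi$, and likewise for $\Theta$, we obtain

$$
\begin{aligned}
&\Phi=(\tfrac83+O(A))(w-k),&&\lambda\Phi-\phi=c_1(w-k)^2,\\
&\Theta=\tfrac43+O(A),&&\lambda\Theta-\theta=c_2(w-k),
\end{aligned}\tag{5.1}
$$

with smooth functions $c_i(U,k)=1+O(A)$.

For every entropy pair, (3.5) gives

$$
\Phi_t+\hat\phi_x=P_\Phi,\qquad\hat\phi=\phi-2\nu\Phi_x-\nabla\Phi\cdot R,\qquad P_\Phi=-\nabla^2\Phi(U_x,2\nu U_x+R)=O(\mathcal G^2).\tag{5.2}
$$

By (3.8), for small $\varepsilon$,

$$
P_\Phi\preceq-c\mathcal G^2,\qquad-P_\Theta\preceq-c\mathcal G^2,\qquad P_E\preceq-c\mathcal G^2.\tag{5.3}
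$$

Let $\mu=\mathcal G^2dx\,dt$ on $[0,T]\times\mathbb R$. Testing the balance for $E$ with a cutoff gives

$$
\mu(\text{any square of side }\ell)\lesssim A^2\ell\qquad(\ell\ge1).\tag{5.4}
$$

Along an admissible path define

$$
Z_k(s)=\int_0^sc_2(U,k)(w-k)\,dr .
$$

Since $\partial_kZ_k(s)=-(1+O(A))s$, there is a unique level $k(s)=k(\gamma,s)=O(A)$ with $Z_{k(s)}(s)=0$. It differs by $O(A^2)$ from the mean of $w$ over $0\le r\le s$.

### 5.2. Weighted inequalities

Fix an admissible path, a level $k$, a number $s\in[s_0,t_0]$, and $\ell$ with $As^{1-2b}\le\ell\le s$. Write $Z=Z_k$ and set

$$
\Xi(t,x)=\int_{\gamma(t)}^x\Theta\,dx'-\int_t^{t_0}(\dot\gamma\Theta-\hat\theta)|_\gamma\,dt',\qquad\omega_\pm=e^{\mp\Xi/\ell},\qquad\mathfrak m_\pm=\max_{r\le s}e^{\pm Z/\ell}.
$$

Then

$$
\Xi_x=\Theta,\qquad\Xi_t=-\hat\theta+\int_\gamma^xP_\Theta\,dx'.\tag{5.5}
$$

On $\gamma$ we have $\dot\gamma\Theta-\hat\theta=Z'+O(e/A)$. Hence $\omega_\pm$ is comparable to $e^{\pm Z/\ell}$ on $\gamma$ for $r\le s$.

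**Lemma 5.1.** *With all integrals restricted to $0\le r\le s$,*

$$
\int e^{Z/\ell}Z'^2dr\lesssim\sum_{r=0,s}\int_{x>\gamma}(|w-k|+A^4)\,\omega_+\,dx+A^2s^{1-\beta/2}\mathfrak m_+,\tag{5.6}
$$

$$
\int e^{-Z/\ell}Z'^2dr+\frac1\ell\iint_{x<\gamma}\omega_-(w-k)^2\lesssim A\ell\big(1+e^{-Z(s)/\ell}\big)+\iint_{x<\gamma}\omega_-\,d\mu+A^2s^{1-\beta/2}\mathfrak m_-.\tag{5.7}
$$

*Proof.* By (5.2) and (5.5),

$$
\frac d{dt}\int_\gamma^\infty\Phi\,\omega_+=\omega_+(\hat\phi-\dot\gamma\Phi)\big|_\gamma+\int_\gamma^\infty\omega_+P_\Phi-\frac1\ell\int_\gamma^\infty\omega_+\Big(\hat\phi\Theta-\Phi\hat\theta+\Phi\int_\gamma^xP_\Theta\Big).
$$

By (5.1), we have $\hat\phi-\dot\gamma\Phi=-c_1(w-k)^2+O(e)$ on $\gamma$, and everywhere

$$
\hat\phi\Theta-\Phi\hat\theta=(\tfrac43+O(A))(w-k)^2-2\nu\Theta\Phi_x+O(\mathcal R+A\mathcal G).
$$

By (5.3), $P_\Phi$ supplies the term $-c\int\omega_+\mathcal G^2$. The accompanying terms $J_0,J_1$ contribute $O(e\,\omega_+)$ on $\gamma$, the $A^4$ terms at the two ends, and $o(1)\int\omega_+\mathcal G^2$.

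By Fubini's theorem, the term containing $P_\Theta$ is $O(A)\int\omega_+\mathcal G^2$. Integrate the term $\Theta\Phi_x$ by parts. For $\mathcal R$, use either Cauchy's inequality or (3.6). These viscous terms are bounded by a small multiple of $\int\omega_+\mathcal G^2$, plus

$$
C\omega_+|_\gamma\big(A\ell^{-1}+\min(\ell^{-1},A^{2+1/48})\big)\lesssim A^2s^{-\beta}\mathfrak m_+ .
$$

Integration in time proves (5.6).

For (5.7), differentiate $\int_{-\infty}^\gamma\Phi\,\omega_-$. Both terms in $(w-k)^2$ change sign, and we use only $|P_\Phi|\lesssim\mathcal G^2$. $\blacksquare$

We shall combine these inequalities with the following consequence of $Z(0)=0$ and the Cauchy–Schwarz inequality:

$$
\int_0^se^{\pm Z/\ell}Z'^2dr\ge\frac{4\ell^2}s\big(\sqrt{\mathfrak m_\pm}-1\big)^2.\tag{5.8}
$$

Put $D(X,s)=[t_0-s,t_0]\times[x_0-3s,x_0+3s]$ and $s_*=A^{-5/2}$.

**Lemma 5.2.** *Let $\gamma$ be admissible and $s_0\le s\le t_0$.*

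1. *For $s_0\le r\le s$, one has $k(r)\le k(s)+CAr^{-b}$.*
2. *Let $As^{-2b}\le d\le1$. If $\iint_{r\le s,\,x<\gamma}e^{-|x-\gamma|/(sd)}d\mu\le c\,sd^2$, then $k(s)-k(s/2)\lesssim d\log(2+A/d)$.*
3. *One has $k(s)-k(s/2)\lesssim(\mu(D(X,s))/s)^{9/20}+As^{-b}$. If $s\le2s_*$, the first term can be omitted.*

*Proof.* Take $k=k(s)$, so that $Z(s)=0$.

With $\ell=As^{1-2b}$, (5.6) and (5.8) give $\mathfrak m_+\lesssim s^{2b}$, because $4b<\beta/2$. Hence $\max Z\lesssim As^{1-b}$. This proves (1) for $r\ge s/2$, and the general case follows by doubling.

With $\ell=sd$, (5.7) and (5.8) give $\mathfrak m_-\lesssim1+A/d$. This bounds $-Z(s/2)$ and proves (2).

For (3), take $d=C(\mu(D(X,s))/s)^{1/2}+As^{-2b}$ in (2). By (5.4), $d\lesssim A$, and the part of the integral outside $D(X,s)$ is $O(se^{-1/d})$. If $s\le2s_*$, one can take $d=As^{-2b}$, since the whole integral is $O(A^4s^2d)$ by (3.6). $\blacksquare$

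### 5.3. Comparison of paths

The numbers $2^js_0$ with $j\ge0$ will be called *dyadic*. For $s\ge s_*$, let $s_1$ be the largest dyadic number not exceeding $\max(s_0,s^{1/20})$. Put

$$
\epsilon_s(X)=As^{-b/20}+\mathbf 1_{s>A^{-45}}\,s_1\,\mu(D(X,s_1))^{1/2}.
$$

By (5.4) and Fubini's theorem, the mean of $\epsilon_s^2$ over any square of side at least $s^{1/2}$ is $O(A^2s^{-b/10})$. Moreover,

$$
\pm\big(k(\gamma^\pm,s_1)-w(X)\big)\ge-C\epsilon_s(X).\tag{5.9}
$$

For $s\le A^{-45}$ this is Proposition 4.2. For $s>A^{-45}$, the oscillation of $U$ on $D(X,s_1)$ is $O(\epsilon_s(X))$ by (3.7), so both inequalities hold for every good path.

**Lemma 5.3.** *Let $s\ge s_*$ and let $\gamma$ be a good path from $X$. Let $X'$ lie at backward time $r'\le4s$, at distance $\varrho\ge As^{1-b/2}$ to the right of $\gamma$. Let $\gamma'$ be a good path from $X'$, and let $\max(2r',s^{1-b/2})\le s'\le t_0$. Then*

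$$
k(\gamma',r)\le k(\gamma,s')+C\frac{\varrho+Ar'}{s'}+CAs^{-b/20}\tag{5.10}
$$

*for $s_1\le r\le s'/2$, as long as $\gamma'$ has not met $\gamma$. Moreover,*

$$
w(X')\le k(\gamma,s')+C\frac{\varrho+Ar'}{s'}+C\epsilon_s(X').\tag{5.11}
$$

*Proof.* Let $\tilde\gamma$ follow $\gamma'$ backward until it meets $\gamma$, and follow $\gamma$ afterwards. If they meet after a time $r_c$, then (4.7) gives $\varrho\lesssim A(r_c+s^{1-\beta})$. Thus $r_c\ge s^{1-b}\ge s_1$. For $r\ge r_c$, the integral of $e$ along $\tilde\gamma$ up to $r$ is at most

$$
A^2r^{1-\beta}+A^2(4s+r)^{1-\beta}\le A^2r^{1-\beta/2}.
$$

So $\tilde\gamma$ is admissible.

Take $k=k(\gamma,s')$. Integrate the balance for $\Theta$ over the region between $\gamma$ and $\tilde\gamma$, for backward times from $r'$ to $s'$. By (5.3) and the positivity of $\Theta+O(\mathcal G^2)$,

$$
\tilde Z_k(s'-r')\le C\varrho+Z_k(s')-Z_k(r')+CAs'^{\,1-\beta/2},
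$$

where $\tilde Z_k$ refers to $\tilde\gamma$. Here $Z_k(s')=0$ and $|Z_k(r')|\lesssim Ar'$. This bounds $k(\tilde\gamma,s'-r')$, and Lemma 5.2(1) for $\tilde\gamma$ gives (5.10). Taking $r=s_1$ and $\gamma'=\gamma^+$ gives (5.11). $\blacksquare$

## 6. $L^\infty$ estimates

**Proposition 6.1.** *Under (3.1), one has $|U-\bar U|\lesssim A^{1+\iota}$.*

The proof occupies this section. For $t\le A^{-5}$ the assertion follows from (3.9).

### 6.1. The upper bound

Consider a good path from a point at time $t_0$, and a scale $s\ge s_0$ with $A^2t_0/2\le s\le A^2t_0$. Apply (5.6) with $k=0$ and $\ell=s$. By (3.9),

$$
\int_0^sw^2dr\lesssim at_0+A^4s+A^2s^{1-\beta/2}.
$$

Since $a\le A^{10}$, it follows that

$$
|k(s)|\lesssim A^{1+\beta/2}.\tag{6.1}
$$

Proposition 4.2 and Lemma 5.2(1) now give $w\le CA^{1+b}$, and likewise $z\le CA^{1+b}$. It remains to prove that $w+z\ge-CA^{1+\iota}$.

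### 6.2. Choice of a point and a scale

A *configuration* consists of a point $X=(t_0,x_0)$, a good path $\gamma_1$ from $X$ for $w$, a good path $\gamma_2$ from $X$ for $z$, and a dyadic $s\le A^2t_0$. Write $k_i(s)=k(\gamma_i,s)$ and $\mathcal H(s)=k_1(s)+k_2(s)$. Define

$$
\mathfrak F=\mathcal H(s)+As^{-\iota}-A\Big(\frac s{At_0}\Big)^\iota .
$$

It suffices to show that $\inf\mathfrak F\ge-CA^{1+\iota}$. One then takes $s=s_0$ and the paths $\gamma^-$.

Choose a configuration, with scale $s^\flat$, at which $\mathfrak F$ is within $A^2T^{-\iota}$ of its infimum. If $t_0\le A^{-5}$ or $2s^\flat>A^2t_0$, we are done by (3.9) or (6.1). We assume that neither holds and derive a contradiction.

Comparison with the scale $2s^\flat$ gives

$$
\mathcal H(2s^\flat)-\mathcal H(s^\flat)\gtrsim A(s^\flat)^{-\iota}+A\big(s^\flat/(At_0)\big)^\iota .
$$

Put $\Delta(s)=\sum_i|k_i(2s)-k_i(s)|$. From now on, $s$ is a dyadic number maximizing $s^{-\iota}\Delta(s)$ on $[s^\flat,t_0/4]$. We write $\Delta=\Delta(s)$ and $k_i=k_i(2s)$. Summing geometric series, we get

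$$
As^{-\iota}+A\big(s/(At_0)\big)^\iota\lesssim\Delta\lesssim A,\tag{6.2}
$$

$$
|k_i(s')-k_i|\lesssim\Delta\,(s'/s)^\iota\qquad(s\le s'\le t_0/2,\ s'\text{ dyadic}),\tag{6.3}
$$

and $|\mathcal H(s^\flat)-k_1-k_2|\lesssim\Delta$. Hence every configuration with scale $s'\le s$ satisfies

$$
\mathcal H(s')\ge k_1+k_2-C\Delta\,(s/s')^\iota.\tag{6.4}
$$

If $s\le s_*$, Lemma 5.2 would give $\Delta\lesssim As^{-b}$, contrary to (6.2). So $s>s_*$. Set

$$
\tau=\Delta^{1-20\iota},\qquad\ell=\tau^{1+\alpha}s,\qquad\ell_1=\tau^{1+6\alpha}s,\qquad\varrho_0=As^{1-b/2}.
$$

By (6.2),

$$
s^{-1}\le As^{-\iota}\le\tau\le A^{1/2},\qquad s/\tau\le t_0/2,\qquad\ell_1\ge s^{1/2},\qquad As^{-b/20}\le\tau^{1+40\alpha}.\tag{6.5}
$$

In particular, $\varrho_0=o(\ell_1)$. For $r\le4s$, each $\gamma_i$ deviates by $o(\ell_1)$ from a line of speed $\pm1$ on any time interval of length $O(\ell_1)$. So a strip of width $O(\ell_1)$ along this part of $\gamma_i$ is covered by $O(s/\ell_1)$ squares of side $\ell_1$.

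### 6.3. Estimates between the two paths

Let $V$ be the state with invariants $(k_1,k_2)$. Define

$$
\mathcal C=\{r\le4s,\ \gamma_1+\varrho_0\le x\le\gamma_2-\varrho_0\},\qquad
\mathcal C'=\{r\le3s,\ \gamma_1+\tfrac14\ell_1\le x\le\gamma_2-\tfrac14\ell_1\}.
$$

**Lemma 6.2.** *There is a function $g\ge\epsilon_s$, with mean square $O(\tau^{2+80\alpha})$ on every square of side $\ell_1$, such that*

$$
|U-V|\lesssim\tau+g\quad\text{on }\mathcal C.\tag{6.6}
$$

*Moreover, $\mu(\mathcal C')\lesssim\tau^2s$.*

*Proof.* Let $X'\in\mathcal C$. Apply (5.11) and its mirror image with a dyadic $s'$ comparable to $s/\tau$. By (6.3), both $w(X')-k_1$ and $z(X')-k_2$ are at most $C(\tau+\epsilon_s(X'))$.

For the lower bound, take the two paths $\gamma^-$ from $X'$. Let $s''$ be the largest dyadic number not exceeding $\max(s_1,\tau^{10}s)$. This is a configuration, so $\mathcal H(s'')\ge k_1+k_2-C\tau$ by (6.4). By (5.9) and Lemma 5.2(3), it follows that $(w+z)(X')\ge k_1+k_2-C(\tau+g(X'))$, where

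$$
g(X')=\epsilon_s(X')+\sum_{\substack{s_1<r\le\tau^{10}s\\ r\text{ dyadic}}}\Big(\frac{\mu(D(X',r))}r\Big)^{9/20}.
$$

This proves (6.6). By (5.4), the mean of $\mu(D(X',r))/r$ on a square of side $\ell_1$ is $O(r/\ell_1)$. This gives the bound for $g$.

Finally, test the balance for the relative energy $E(U|V)=E(U)-E(V)-\nabla E(V)\cdot(U-V)$ with a function $\chi$. We take for $\chi$ a product of cutoffs in $(x-\gamma_1)/\ell_1$, $(\gamma_2-x)/\ell_1$ and $r/s$, equal to one on $\mathcal C'$ and supported in $\mathcal C$. By (5.3),

$$
\mu(\mathcal C')\lesssim\iint(|\chi_t|+|\chi_x|)\big(|U-V|^2+A\mathcal G\big)\lesssim\tau^2s+A^3s^{1-\beta}+A^2s\,\ell_1^{-1/2}.
$$

The three terms come from (6.6), (4.7) and (5.4), respectively. All are $O(\tau^2s)$ by (6.5). $\blacksquare$

### 6.4. Regularity of the incoming waves

Let $\Sigma=\{r\le2s,\ \frac12\ell_1\le x-\gamma_1\le2\ell_1\}$. Its part with $r\ge10\ell_1$ lies in $\mathcal C$.

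**Lemma 6.3.** *There is a Lipschitz function $\bar z$ of $x-\lambda'(V)t$, with values $O(A)$, such that*

$$
|\bar z-k_2|\lesssim\tau,\qquad|\bar z'|\lesssim\tau/\ell_1,\qquad\iint_{\Sigma\cap\{r\ge10\ell_1\}}(z-\bar z)^2\lesssim\tau^{2+3\alpha}s\,\ell_1 .
$$

*Proof.* Put $\Sigma'=\Sigma\cap\{r\ge\tau^{3\alpha}s\}$. Let $s^\sharp$ be the largest dyadic number not exceeding $\tau^{3\alpha}s/100$. For $X'\in\Sigma'$, let $\gamma'$ be the path $\gamma^-$ for $z$ from $X'$. During its first $s^\sharp$ units of backward time, it stays in $\mathcal C'$, at distance at least $\tau^{3\alpha}s$ from $\gamma_2$.

We claim that

$$
k(\gamma',s^\sharp)\le z(X')+C\tau^{1+3\alpha}+C\epsilon_s(X')\tag{6.7}
$$

outside an exceptional subset of $\Sigma'$ of measure $O(\tau^{3\alpha}|\Sigma|)$. We put the points where $g>\tau$ in the exceptional set. By (5.9), we must sum the increments $k(\gamma',r)-k(\gamma',r/2)$ over dyadic $r\in(s_1,s^\sharp]$.

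*Step 1: the scales $r\le\tau^{7/5}s$.* Here $D(X',r)\subset\mathcal C'$. By Lemma 6.2, the mean of $\mu(D(X',r))/r$ over $\Sigma'$ is $O(\tau^2r/\ell_1)$. Hence the sum over $r$ of the powers $9/20$ of these quantities has mean $O(\tau^{1.07})$. Lemma 5.2(3), (6.5) and Chebyshev's inequality give the required bound for these scales.

*Step 2: the scales $r>\tau^{7/5}s$.* Let $(\Theta',\theta')$ be the mirror image of $(\Theta,\theta)$ at level $k_2$. Define $\Lambda$ by

$$
\Lambda_x=\Theta',\qquad\Lambda_t=-\hat\theta'+\int_{x_0}^xP_{\Theta'}\,dx' .
$$

Along $\gamma'$, up to a time $r''\le r$, the change of $\Lambda$ is at most

$$
Cr''|k(\gamma',r'')-k_2|+CAr^{1-\beta}+C\mu(\mathcal C').
$$

We show that this is $O(\tau^{1/2}r)$. For the last two terms, use (6.5) and Lemma 6.2. If $s\le A^{-45}$, the first term is $O(Ar)$, and $A\le\tau^{1/2}$. If $s>A^{-45}$, the times $r''\le s_1$ contribute $O(As_1)\le\tau r$. For $r''\ge s_1$ we have $|k(\gamma',r'')-k_2|\lesssim\tau$. Indeed, the upper bound follows from (5.10), relative to $\gamma_2$. The lower bound follows from Lemma 5.2(1), the two-sided form of (5.9), and (6.6).

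Consequently the strip of width $\tau^{1/2}r$ to the right of this part of $\gamma'$ lies in

$$
\mathcal S(X')=\mathcal C'\cap\{|\Lambda-\Lambda(X')|\le C\tau^{1/2}r\}.
$$

Both $\Lambda_x$ and $-\hat\theta'$ equal $\frac43+O(A)$, and $\mu(\mathcal C')=o(\ell_1)$. So a subset of $\Sigma'$ on which $\Lambda$ varies by at most $L$ has duration $O(L+\ell_1)$, and its time slices have length $O(\min(L,\ell_1))$. Its measure is therefore $O(L\ell_1)$.

By Fubini's theorem, the mean of $\mu(\mathcal S(X'))$ over $\Sigma'$ is $O(\tau^{5/2}r)$. Hence $\mu(\mathcal S(X'))\le\tau^{9/4}r$ outside a set of relative measure $O(\tau^{1/4})$.

For such $X'$, the mirror image of Lemma 5.2(2) applies with $d=\tau^{1+6\alpha}$, because the weight is at most $\exp(-\tau^{-1/2})$ outside the strip. The increment is thus $O(\tau^{1+6\alpha}\log(1/\tau))$. There are $O(\log(1/\tau))$ such scales, and (6.7) follows.

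*Step 3: construction of $\bar z$.* Let $\Sigma_j=\Sigma\cap\{j\ell_1\le r<(j+1)\ell_1\}$. Take $X'\in\Sigma_j\subset\Sigma'$ and $X''\in\Sigma_{j+n}$, with $n=2$ or $3$. Then $X''$ lies to the left of $\gamma'$, at a distance between $\ell_1/4$ and $10\ell_1$. The mirror image of (5.11) with $s'=s^\sharp$, combined with (6.7), gives

$$
z(X'')\le z(X')+f(X')+f(X''),\qquad f=C\big(\tau^{1+3\alpha}+g+\tau\mathbf 1_{\text{exceptional}}\big).
$$

For exceptional $X'$ this inequality follows from (6.6). The mean of $f$ over $\Sigma'$ is $O(\tau^{1+3\alpha})$.

Let $z_j$ and $f_j$ be the means of $z$ and $f$ on $\Sigma_j$. The mean of $|z(X'')-z(X')|$ is then at most $z_j-z_{j+n}+2(f_j+f_{j+n})$. The differences telescope. Using both $n=2$ and $n=3$, we obtain

$$
\sum_j\Big(|z_{j+1}-z_j|+\frac1{|\Sigma_j|}\iint_{\Sigma_j}|z-z_j|\Big)\lesssim\frac s{\ell_1}\,\tau^{1+3\alpha}.
$$

The sum runs over the complete pieces contained in $\Sigma'$; the last few are estimated by (6.6). For all other indices put $z_j=k_2$. In all cases $|z_j-k_2|\lesssim\tau$.

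Let $\bar z$ be the piecewise affine function of $x-\lambda'(V)t$ which equals $z_j$ at the point $r=j\ell_1$, $x=\gamma_1+\ell_1$. We extend it by constants. Consecutive nodes are $(2+o(1))\ell_1$ apart, which gives the first two bounds.

On $\mathcal C$ we have $(z-\bar z)^2\lesssim\tau|z-\bar z|+g^2$, and $|\Sigma\setminus\Sigma'|\lesssim\tau^{3\alpha}|\Sigma|$. The third bound follows. $\blacksquare$

### 6.5. The contradiction

We apply (5.7) to $\gamma_1$ on $0\le r\le2s$, with $k=k_1$ and $\ell=\tau^{1+\alpha}s$. Then $Z(0)=Z(2s)=0$. Denote the left side of (5.7) by $\mathcal L$.

**Lemma 6.4.** *One has*

$$
\iint_{x<\gamma_1}\omega_-\,d\mu\le o(1)\,\mathcal L+CA\ell+C\tau^{2+3\alpha}s\,\mathfrak m_- .
$$

*Proof.* Let $\tilde V$ be the state with invariants $(k_1,\bar z)$. Then

$$
|\tilde V_x|\lesssim\tau/\ell_1,\qquad|\tilde V_t+F(\tilde V)_x|\lesssim\tau^2/\ell_1 .
$$

Put $\tilde E=E(U|\tilde V)$ and $\tilde Q=Q(U)-Q(\tilde V)-\nabla E(\tilde V)\cdot(F(U)-F(\tilde V))$. The relative energy identity for (3.5) is

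$$
\tilde E_t+\partial_x\big(\tilde Q+O(|U-\tilde V|\mathcal G)\big)=P_E+\frac\tau{\ell_1}\,O\big(\mathcal G+|U-\tilde V|^2+\tau|U-\tilde V|\big).\tag{6.8}
$$

The quadratic parts of $\tilde E$ and $\tilde Q$ are diagonal in the Riemann invariants. Therefore

$$
\tilde Q-\lambda\tilde E\le-c(z-\bar z)^2+CA(w-k)^2,\qquad|\tilde Q-\lambda\tilde E|\lesssim(z-\bar z)^2+|w-k|^3.\tag{6.9}
$$

Test (6.8) with

$$
\omega=\omega_-\,\chi\Big(\frac1{\ell_1}\int_{\gamma_1}^x\Theta\,dx'\Big),
$$

where $\chi$ is smooth and nonincreasing, equals $1$ on $(-\infty,1]$, and vanishes on $[2,\infty)$. The factor $\chi'$ is supported in $\Sigma$.

By (5.3), $P_E$ supplies the term $-c\iint\omega\,d\mu$. The terms at $r=0$ and $r=2s$ are $O(A\ell)$. Each term containing $\int_{\gamma_1}^xP_\Theta$ is $o(1)\iint\omega\,d\mu$, by Fubini's theorem and the monotonicity of $\chi$. The other terms are of two kinds.

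*Terms in which $\chi$ is not differentiated.* We use (5.1), (5.5), (6.9), Cauchy's inequality and $\tau/\ell_1=\tau^{1-5\alpha}/\ell$. Apart from a small multiple of $\iint\omega\,d\mu$, these terms are at most

$$
\frac1\ell\iint\omega\Big(-c(z-\bar z)^2+o(1)(w-k)^2+C\tau^3+C\frac{\tau^2\ell}{\ell_1^2}\Big).
$$

The last two summands contribute $O(\tau^{2+3\alpha}s\,\mathfrak m_-)$. For the summand in $(w-k)^2$, the region $x<\gamma_1$ contributes $o(1)\mathcal L$.

In the region $x>\gamma_1$, the part $r\le10\ell_1$ contributes $O(A\ell)$, since $\omega\lesssim1$ there. We split the rest at $x=\gamma_1+\varrho_0$. By (6.5) and (6.6), it contributes at most

$$
C\mathfrak m_-\frac s\ell\big(A^2\varrho_0+\tau^2\ell_1\big)\lesssim\tau^{2+3\alpha}s\,\mathfrak m_- .
$$

*Terms containing $\chi'$.* We have

$$
\partial_t\int_{\gamma_1}^x\Theta\,dx'=-\hat\theta-Z'+O(e/A)+\int_{\gamma_1}^xP_\Theta\,dx' .
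$$

By (5.1) and (6.9), these terms are therefore bounded by

$$
\frac C{\ell_1}\iint_\Sigma e^{-Z/\ell}\Big((z-\bar z)^2+|w-k|^3+\tilde E|Z'|+Ae+A\mathcal G\Big).
$$

The last two summands contribute $O(\mathfrak m_-(A^3s^{1-\beta}+A^2s\ell_1^{-1/2}))$, as in Lemma 6.2. For the others, the part $r\le10\ell_1$ again contributes $O(A\ell)$. On the rest of $\Sigma$ we use Lemma 6.3 and the inequalities

$$
\tilde E|Z'|\le\tau^\alpha Z'^2+\tau^{-\alpha}\tilde E^2,\qquad|w-k|^3+\tilde E^2\lesssim\tau^3+g^2 .
$$

By (6.5), the total is at most $o(1)\mathcal L+CA\ell+C\tau^{2+3\alpha}s\,\mathfrak m_-$. $\blacksquare$

Combining Lemma 6.4 with (5.7), (5.8) and (6.5), we obtain

$$
\tau^{2+2\alpha}s\,\big(\sqrt{\mathfrak m_-}-1\big)^2\lesssim A\ell+\tau^{2+3\alpha}s\,\mathfrak m_- .
$$

Thus $\mathfrak m_-\lesssim\tau^{-2}$, and $-Z(s)\lesssim\ell\log(1/\tau)$. In other words,

$$
k_1(2s)-k_1(s)\lesssim\tau^{1+\alpha}\log(1/\tau).
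$$

Lemma 5.2(1) and (6.5) bound $k_1(s)-k_1(2s)$ by the same quantity. The argument for $k_2$ is the mirror image. Hence

$$
\Delta\lesssim\Delta^{(1-20\iota)(1+\alpha)}\log(1/\Delta).
$$

The exponent exceeds one, while $0<\Delta\lesssim A$. This is impossible for small $A$, and Proposition 6.1 is proved. $\blacksquare$

## 7. Proof of Theorem 2.1

Put $A=a^{1/10}$. By Lemma A.2, a solution satisfying (3.1) exists for $T=2$. Suppose that it exists and satisfies (3.1) up to an integer time $T$.

Since $m=\tilde m+O(A^2)$, Proposition 6.1 gives $|\eta|+|\bar u|\lesssim A^{1+\iota}$. Apply (A.3) to $W$, with the weight (3.3) and $\kappa=\kappa_0$. By (A.2),

$$
\sup_\square\,[W]_{11,\square}\lesssim A^{1+\iota}+A^2+a\lesssim A^{1+\iota}.
$$

Lemma A.2, applied at time $T-1$, extends the solution to $[0,T+1]$ with norm at most $CA^{1+\iota}\le A$. By induction the solution is global and satisfies (2.3).

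Uniqueness follows from Lemma A.2. The last assertion of the theorem follows from (3.7) and (5.4). $\blacksquare$

## 8. Proofs of Theorems 2.2 and 2.3

We use the following theorem of DiPerna [DP]; see also [Da].

> Let a sequence take values in a small neighborhood of a state at which a $2\times2$ system is strictly hyperbolic and genuinely nonlinear. Suppose that $\Phi_t+\phi_x$ is precompact in $H^{-1}_{\rm loc}$ along the sequence, for every smooth entropy pair. Then a subsequence converges almost everywhere.

*Proof of Theorem 2.2.* On a bounded set of the rescaled variables, (5.4) gives $\iint(\mathcal G^\delta)^2\lesssim\delta$. By (5.2),

$$
\Phi(U^\delta)_t+\phi(U^\delta)_x=\partial_xO(\mathcal G^\delta)+\delta^{-1}O\big((\mathcal G^\delta)^2\big).
$$

The first term tends to zero in $H^{-1}_{\rm loc}$, and the second is bounded in $L^1_{\rm loc}$. The left side is bounded in $W^{-1,\infty}$. By Murat's lemma [M], it is precompact in $H^{-1}_{\rm loc}$. Hence a subsequence of $U^\delta$ converges almost everywhere.

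By (3.7) and Lemma 3.2, the rescaled quantities $\tilde m-m$, $v-(\bar u,0)$, $U_x$ and $R$ tend to zero in $L^2_{\rm loc}$. At $t=0$, $(\tilde m-m)^\delta$ is $\delta$ times the derivative of a bounded function, so it tends to zero weakly. The stated convergences follow, and (3.5) passes to the limit with the stated data.

It remains to pass to the limit in (1.2). The normal stress condition gives $q-\eta=O(G)$ at $\xi=1$. The vertical momentum equation and (3.4) show that the $L^2$ norm of $\partial_\xi q$ above a cell is $O(G)$. Therefore

$$
\mathfrak e^\delta-E(U^\delta)\to0,\qquad\mathfrak q^\delta-Q(U^\delta)\to0\qquad\text{in }L^2_{\rm loc}.
$$

Since $\mathfrak e^\delta_t+\mathfrak q^\delta_x=-\mathcal D^\delta$, we obtain (2.4), the inequality (1.4), and the assertion at $t=0$. $\blacksquare$

*Proof of Theorem 2.3.* By uniqueness the solution is periodic, and the means $h_*,m_*$ are conserved. The lower bound is Jensen's inequality.

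For the upper bound we use the scaling argument of Chen and Frid [CF]. Suppose there are solutions with $L_n/t_n\to0$ whose excess energy at time $t_n$ stays above a positive number. Apply Theorem 2.2, along a subsequence, with $\delta=1/t_n$. The rescaled periods tend to zero, so the limit is the constant state $\lim(h_*,m_*)$.

By strong convergence, the excess energy averaged over $0<t<t_n$ tends to zero. But the energy per period is nonincreasing, by (1.2). This is a contradiction. $\blacksquare$

## Appendix A. The linear problem

In the strip $\mathbb R\times(0,1)$ consider

$$
\begin{cases}
v_t-\nabla\cdot(2\nu\mathbb Dv)+\nabla q=f,\quad\nabla\cdot v=\nabla\cdot\mathbf g,\\
(2\nu\mathbb Dv-qI)e_2+(\eta-\sigma\eta_{xx})e_2=\mathbf b,\quad\eta_t-v_2=d&\text{at }\xi=1,\\
v_2=\partial_\xi v_1=0&\text{at }\xi=0.
\end{cases}\tag{A.1}
$$

The data $\mathcal F$ belong to the class

$$
\begin{gathered}
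f\in L^2_tL^2,\qquad\mathbf g\in H^1_tL^2,\qquad\nabla\cdot\mathbf g\in L^2_tH^1\cap H^{1/2}_tL^2,\\
\mathbf b\in L^2_tH^{1/2}\cap H^{1/4}_tL^2,\qquad d\in L^2_tH^{3/2},\qquad(v_0,\eta_0)\in H^1\times H^2 .
\end{gathered}
$$

We require $\nabla\cdot v_0=\nabla\cdot\mathbf g(0)$, and $v_{0,2}=\mathbf g_2=0$ at $\xi=0$. The norms $[\mathcal F]_{k,\square}$ are defined as for $W$. They include the initial data on the cells touching $t=0$.

We use the following maximal regularity theorem.

> On a finite time interval, (A.1) has a unique solution in the class (2.1), with norm bounded by that of the data.

Reflection across $\xi=0$ turns (A.1) into the Stokes problem with surface tension on both sides of a strip. The statement is then the case $p=q=2$ of the maximal regularity theorem of Shibata [S]. The gravity term is of lower order.

The theorem extends to weighted spaces. Let $\omega(x)^2$ be a $\kappa$-weight. Multiplication by $\omega$ produces commutators of relative size $O(\kappa)$. For the divergence, one uses

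$$
\nabla\cdot(\omega v)=\nabla\cdot\Big(\omega\mathbf g+e_2\int_0^\xi\omega'(v_1-\mathbf g_1)\Big).
$$

A Neumann series gives the weighted result for small $\kappa$. Translating the weight gives the result in the uniformly local spaces. Horizontal derivatives commute with (A.1).

The flattened form of (1.1) is (A.1) with a nonlinear right side $\mathcal N(W)$, whose components are as follows.

- $\mathbf g=(-\eta v_1,\ \xi\eta_xv_1)$ and $d=-\eta_xv_1$.
- Each term of $f$ is a smooth function of $(\xi,\eta,\eta_x)$ times a component of $(\eta,\eta_x)\otimes(\nabla^2v,\nabla q)$ or of $(v,\eta_t,\eta_x,\eta_{xx})\otimes\nabla v$.
- After the stress condition is split into normal and tangential parts, each term of $\mathbf b$ is such a function times a component of $(\eta,\eta_x)\otimes(\nabla v,\eta_{xx})$.

By the product estimates in $x$, for $k\ge2$ the map $\mathcal N$ is smooth near zero between the above classes on each cell. It vanishes to second order at zero and commutes with translations. Hence, under (3.1),

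$$
[\mathcal N(W)]_{11,\square}\lesssim A[W]_{11,\square},\qquad[\partial_x\mathcal N(W)]_{10,\square}\lesssim A[\partial_xW]_{10,\square}.\tag{A.2}
$$

For a $\kappa$-weight write $\|W\|_k^2=\sum_\square(\sup_\square\varpi)[W]^2_{k,\square}$, and similarly for $\mathcal F$. Put $\bar v=\int_0^1v_1\,d\xi$.

**Lemma A.1.** *There is $\kappa_0>0$ such that, for $\kappa\le\kappa_0$ and uniformly in $T$, solutions of (A.1) satisfy*

$$
\|W\|_k\lesssim\|(\eta,\bar v)\|_\varpi+\|\mathcal F\|_k\qquad(1\le k\le11),\tag{A.3}
$$

$$
\|\partial_xW\|_{k-1}\lesssim\kappa^{1/4}\|W\|_1+\kappa^{-1}\|\mathcal F\|_k\qquad(2\le k\le11).\tag{A.4}
$$

*Proof.* Apply weighted maximal regularity on $(0,2)$, and with a time cutoff on each interval $(n-3,n)$. Sum over $n$ and interpolate the terms produced by the cutoff. This gives

$$
\|W\|_k\lesssim\|(v,\eta)\|_\varpi+\|\mathcal F\|_k.\tag{A.5}
$$

Testing (A.1) with $\varpi v$ gives

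$$
\sup_t\int\varpi\big(|v|^2+\eta^2+\eta_x^2\big)+\|\mathbb Dv\|_\varpi^2\lesssim\mathcal B^2,\qquad\mathcal B:=\kappa^{1/2}\|W\|_1+\kappa^{-1/2}\|\mathcal F\|_1 .
$$

Hence $\|v_2\|_\varpi+\|\partial_xv_1\|_\varpi\lesssim\mathcal B$. By interpolation, $\|\partial_xv_2\|_\varpi^2\lesssim\mathcal B\|W\|_1$. Since $\partial_\xi v_1=2(\mathbb Dv)_{12}-\partial_xv_2$, we obtain

$$
\|v-\bar ve_1\|_\varpi+\|\bar v_x\|_\varpi\lesssim\kappa^{1/4}\|W\|_1+\kappa^{-1}\|\mathcal F\|_1.\tag{A.6}
$$

Every $\kappa$-weight is a $\kappa_0$-weight. So (A.5), together with (A.6) for a small fixed $\kappa_0$, proves (A.3).

Next, average the horizontal equation and $\xi$ times the vertical equation, and eliminate $\int q\,d\xi$. The result is

$$
\eta_x-\sigma\eta_{xxx}+\partial_t\Big(\bar v+\partial_x\int_0^1\xi v_2\,d\xi\Big)=r_0+\partial_xr_1+\partial_x^2r_2,\qquad\|r_j\|_\varpi\lesssim\mathcal B .
$$

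Test this with $\varpi\eta_x$ and integrate by parts in $t$ and $x$. The time derivative contributes $\iint\varpi\big(\eta_t\bar v_x+\eta_{xxt}\int\xi v_2\big)$, terms at $t=0$ and $t=T$, and $O(\kappa\|W\|_1^2)$. All of these are $O(\mathcal B\|W\|_1)$. Thus $\|\eta_x\|_\varpi$ is also bounded by the right side of (A.6). Applying (A.3) to $\partial_xW$ proves (A.4). $\blacksquare$

**Lemma A.2.** *Suppose that $\partial_x^j(v_0,\eta_0)$, $j\le11$, have uniformly local $H^1\times H^2$ norms at most $a'$, with $a'$ small. Then (1.1) has a solution on $[0,2]$ with $\sup_\square[W]_{11,\square}\lesssim a'$. Solutions of small norm are unique on any time interval of length between $1$ and $2$.*

*Proof.* Apply the contraction principle to $W\mapsto$ the solution of (A.1) with right side $\mathcal N(W)$. We work in a small ball of the uniformly local class, among functions with the given initial values. The compatibility condition is the incompressibility of $u_0$. Since $\mathcal N$ is smooth and vanishes to second order, the map is a contraction. $\blacksquare$
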